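\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\title[The Bergman kernel and metric without finite type]{The Bergman kernel and metric of pseudoconvex domains in $\C^2$ without finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the size of the Bergman kernel on the diagonal for every smooth bounded pseudoconvex domain in $\C^2$. It is given by a tangential radius computed from the Levi form, up to a power of the logarithm of that radius. We estimate the Bergman metric and its holomorphic sectional curvature in the same generality, with a loss smaller than every power of the radius. An example shows that some loss is unavoidable in all three estimates. In particular, the Bergman curvature of a smooth bounded pseudoconvex domain in $\C^2$ can be unbounded.
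\end{abstract}

\section{Introduction}
This article describes the boundary behaviour of the Bergman kernel on the diagonal $\kappa_D$, the Bergman metric $B_D$, and its holomorphic sectional curvature $H_D$, for an arbitrary smooth bounded pseudoconvex domain $D\subset\C^2$. We make no assumption on type, convexity or symmetry, and we allow any approach to the boundary.

Let $p\in D$ be near $bD$, and let $d=d(p)$ be its distance to $bD$. Choose unitary affine coordinates $(z,w)$ in which the nearest boundary point is $0$, $p=(0,id)$, and $D$ is locally
\[
\{\im w>\varphi(z,\re w)\},\qquad \varphi(0)=0,\quad \nabla\varphi(0)=0 .
\]
We use $z=x_1+ix_2$ and $t=\re w$ as coordinates on $bD$, and put $W(z,t)=t+i\varphi(z,t)$. The complex tangent space is spanned by the real vector fields $X_j=\partial_{x_j}+a_j\partial_t$ determined by $(X_1+iX_2)W=0$. We have
\[
[X_1,X_2]=-\lambda\,\partial_t,
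\]
where $\lambda\ge0$ is a positive multiple of the Levi form. A curve tangent to the span of $X_1,X_2$ is called \emph{horizontal}. Let $(z,T(z,y))$ be the endpoint of the horizontal lift of the segment $[0,z]$ that starts at $(0,y)$. Put
\[
J=\partial_yT,\qquad \Gamma(z,y)=W(z,T(z,y)).
\]
We fix a sufficiently small radius $R\le1$, depending only on $D$.

\begin{defn}\label{def}
For $0<r\le R$, let
\[
m(r)=\frac1{2\pi}\int_{|z|<r}\log\frac r{|z|}\;\frac{\lambda(z,T(z,0))}{J(z,0)}\,dA(z).
\]
Let $\rho=\rho(p)$ be the point of $(0,R]$ where $r(d-m(r))$ is largest. Define
\[
s=d-m(\rho),\qquad d^*=\frac{\rho s}{d}=\max_{0<r\le R}r\Big(1-\frac{m(r)}d\Big),\qquad
\gamma=\frac1{2\pi i}\int_{|z|=\rho}\frac{\Gamma(z,0)}{z^2}\,dz .
\]
We call $d^*=d^*(p)$ the \emph{tangential radius} at $p$.
\end{defn}

\begin{exmp}
If $\varphi$ does not depend on $t$, then $\lambda=\Delta\varphi$, $J=1$, and $m(r)$ is the mean of $\varphi$ over $|z|=r$. For $\varphi=|z|^{2k}$ we get $d^*\approx d^{1/2k}$. For $\varphi=e^{-1/|z|^2}$ we get $d^*\sim(\log 1/d)^{-1/2}$, which is the tangential distance used in \cite{J1}.
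\end{exmp}

For domains of finite type the answer has long been known.

\begin{thm}[Catlin \cite{Ca}, McNeal \cite{Mc}]\label{old}
Let $D\subset\C^2$ be a smooth bounded pseudoconvex domain of finite type. There is a radius $\tau(p)$, determined by $d(p)$ and finitely many derivatives of the Levi form, such that near $bD$
\[
\kappa_D(p)\approx d^{-2}\tau^{-2},\qquad B_D(p;\xi)\approx|\xi_1|/\tau+|\xi_2|/d,\qquad |H_D(p;\xi)|\lesssim1 .
\]
\end{thm}

Our main result removes the finite type hypothesis.

\begin{thm}\label{main}
There is an absolute constant $A$ with the following property. Let $D\subset\C^2$ be a smooth bounded pseudoconvex domain, and put
\[
L(p)=3+\log\frac1{d^*(p)},\qquad \mathcal E(p)=\exp\big(A(\log L(p))^3\big).
\]
Then there is $C>0$ such that, for all $p\in D$ near $bD$ and all $\xi\in\C^2\setminus\{0\}$,
\begin{enumerate}
\item $\displaystyle \frac1{C\,L(p)^{A}}\le\frac{\kappa_D(p)}{d(p)^{-2}d^*(p)^{-2}}\le C$,\\[1mm]
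\item $\displaystyle \frac1{C\,\mathcal E(p)}\le\frac{B_D(p;\xi)}{|\xi_1|/\rho+|\xi_2-\gamma\xi_1|/s}\le C\,\mathcal E(p)$, and\\[1mm]
\item $\displaystyle \frac1{C\,\mathcal E(p)}\le 2-H_D(p;\xi)\le C\,\mathcal E(p)$.
\end{enumerate}
\end{thm}

The losses depend only on $d^*$, and they are $O((d^*)^{-\epsilon})$ for every $\epsilon>0$. This matters because $d^*$ can tend to zero extremely slowly at an infinite type point, so that even a factor $\log(1/d)$ would hide it. For instance, the theorem gives
\[
\frac{\log\big(d(p)^2\kappa_D(p)\big)}{\log(1/d^*(p))}\longrightarrow2\qquad\text{as }d^*(p)\to0
\]
on every smooth bounded pseudoconvex domain in $\C^2$. None of the three losses can be replaced by a constant.

\begin{thm}\label{ex}
There are a smooth bounded pseudoconvex domain $D\subset\C^2$ and points $p_k\to0\in bD$ on the inner normal at $0$ such that, with $e_1=(1,0)$,
\begin{enumerate}
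\item $\kappa_D(p_k)\le C\,d(p_k)^{-2}d^*(p_k)^{-2}L(p_k)^{-2}$ and $L(p_k)\to\infty$ along odd $k$, and
\item $\rho(p_k)B_D(p_k;e_1)\to0$ and $H_D(p_k;e_1)\to-\infty$ along even $k$.
\end{enumerate}
\end{thm}

Thus the exponent in Theorem \ref{main}(1) must be at least $2$. We do not know whether $2$ suffices, or whether $\mathcal E$ can be replaced by a power of $L$.

Exact boundary limits were found by H\"ormander \cite{Ho} at strongly pseudoconvex points, and by Boas, Straube and Yu \cite{BSY} at a large class of finite type points. For kernel estimates on finite type domains in $\C^2$, see also \cite{NRSW}. At infinite type points, limits were studied by Kim and Lee \cite{KL}, by Jaiswal \cite{J1}, whose paper is our starting point, and recently by Shimogai \cite{Sh}. Optimal bounds were obtained by Bharali \cite{Bh1,Bh2} and Jaiswal \cite{J2}. These infinite type results have no loss, and several hold in all dimensions, but they concern defining functions built from radial functions of the tangential variables. Sharp estimates without finite type are also known for $\C$-convex domains \cite{NPZ} and for constant Levi rank \cite{Fu,Yoo}. For a general smooth bounded pseudoconvex domain in $\C^2$, the Ohsawa--Takegoshi theorem \cite{OT} and an inscribed ball give $d^{-2}\lesssim\kappa_D\lesssim d^{-3}$. Herbort \cite{He} found a smooth pseudoconvex domain with unbounded Bergman curvature in $\C^3$.

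As in \cite{Ca}, we use bounded plurisubharmonic weights with large Hessian. The difficulty is that the Levi form may be concentrated on tiny sets. It is then detected only by the vertical displacement of horizontal curves that go around those sets. Such displacements underlie the geometry of Nagel, Stein and Wainger \cite{NSW}. The effect of a concentrated Levi form, which is a version of the Aharonov--Bohm effect, was exploited by Christ and Fu \cite{CF} for Hartogs domains, and our example uses the same effect. To build the weight, we note that pseudoconvexity makes the displacement monotone. Horizontal spirals therefore spread apart, and a length--area argument bounds the Green operator of $X_1^2+X_2^2$. A supremum construction, in the spirit of Oka's lemma, turns this bound into a weight.

Section \ref{prelim} collects the $L^2$ tools. In Section \ref{results} we construct the weight, treat translation invariant domains, and prove Theorem \ref{main}. Theorem \ref{ex} is proved in Section \ref{example}.

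\section{Preliminaries}\label{prelim}
We write $\D_r=\{|z|<r\}$. Until Section \ref{approx}, all implied constants are absolute unless we say otherwise.

For a domain $G\subset\C^2$, $p\in G$, $\xi\ne0$ and $j=0,1,2$, define
\[
I_j^G(p;\xi)=\inf\big\{\|f\|^2_{L^2(G)}: f\in A^2(G),\ f=O(|\cdot-p|^j),\ (\xi\cdot\partial)^jf(p)=1\big\}.
\]
These extremal integrals increase with $G$. The Bergman--Fuchs formulae \cite{Be} state that
\begin{equation}\label{BF}
\kappa_G=\frac1{I_0^G},\qquad B_G^2=\frac{I_0^G}{I_1^G},\qquad 2-H_G=\frac{(I_1^G)^2}{I_0^GI_2^G}.
\end{equation}

We use H\"ormander's theorem \cite{Ho} in the following form (see \cite{De,Bl}). Let $\Phi$ be plurisubharmonic on a pseudoconvex domain, and let $v$ be a $\bar\partial$-closed $(0,1)$-form with $i\bar v\wedge v\le H\,i\partial\bar\partial\Phi$ for a locally bounded function $H\ge0$. Then $\bar\partial u=v$ has a solution with $\int|u|^2e^{-\Phi}\le\int He^{-\Phi}$. The next lemma is a standard consequence (cf.\ \cite{Ca,DFH}).

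\begin{lem}\label{loc}
Let $G\subset\C^2$ be pseudoconvex and $p\in G$. Let $\zeta$ map an open set $U\ni p$ biholomorphically onto the unit ball, with $\zeta(p)=0$. Suppose that $\Psi$ is plurisubharmonic on $G$, that $|\Psi|\le Q$ with $Q\ge1$, and that $\Psi-|\zeta|^2$ is plurisubharmonic on $G\cap U$. Then each $f\in A^2(G\cap U)$ has the same $2$-jet at $p$ as some $F\in A^2(G)$ with $\|F\|\le e^{CQ}\|f\|$.
\end{lem}

\begin{proof}
Let $\chi(\zeta)$ be a fixed cut-off function equal to $1$ near $0$. For a large absolute constant $C'$, the function $\Phi=C'\Psi+8\chi\log|\zeta|$ is plurisubharmonic on $G$, and $\Phi-|\zeta|^2$ is plurisubharmonic on $G\cap U$. Solve $\bar\partial u=f\bar\partial\chi$ with the weight $\Phi$. Then $u$ vanishes to order three at $p$, and $F=\chi f-u$ has the required properties.
\end{proof}

If $G$ is bounded and $U$ is a ball centred at $p$, we may take $\Psi=|\zeta|^2$. This gives the usual localization, with a constant that depends only on the diameter of $G$ and the radius of $U$.

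The following version of the extension theorem goes back to Ohsawa \cite{Oh}. We include a proof because we need the dependence on $\eta$.

\begin{lem}\label{OT}
Let $u$ be subharmonic on a domain $G_0\subset\C$ containing $0$, with $u(0)>-\infty$, and let $0<\eta\le1$. There is a holomorphic function $f$ on $G_0$ with $f(0)=1$ and
\[
\int_{G_0}|f|^2e^{-2u}(1+|z|^2)^{-1-\eta}\,dA\lesssim\eta^{-1}e^{-2u(0)} .
\]
\end{lem}

\begin{proof}
Apply the Ohsawa--Takegoshi theorem \cite{OT} on the bounded pseudoconvex domain
\[
\{|z_1|^2+|z_2|^2<1,\ z_2\ne0,\ z_1/z_2\in G_0\},
\]
with density $e^{-2u(z_1/z_2)}|z_2|^{2\eta-2}$. It extends the function $1$ from $\{z_1=0\}$ with squared norm $\lesssim\eta^{-1}e^{-2u(0)}$. Averaging over the diagonal circle action gives an extension of the form $f(z_1/z_2)$. Substitute $z_1=zz_2$ and integrate in $z_2$.
\end{proof}

If $\nu$ is a positive measure on $\D_4$ of mass at most $1/2$, Jensen's inequality gives
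\begin{equation}\label{Jensen}
\int_{\D_4}\exp\Big(-2\int\log|z-\zeta|\,d\nu(\zeta)\Big)dA(z)\lesssim1 .
\end{equation}

Finally, let $\psi$ be continuous on a plane domain $G_0$, and let $\Omega=\{z\in G_0,\ \im w>\psi(z)\}$. Write $\|g\|_{\tau\psi}^2=\int_{G_0}|g|^2e^{-2\tau\psi}dA$. By the Paley--Wiener theorem (see \cite{Ha}), $A^2(\Omega)$ consists of the functions $F=\int_0^\infty g_\tau(z)e^{i\tau w}d\tau$, with $g_\tau$ holomorphic, for which
\[
\|F\|^2=\pi\int_0^\infty\|g_\tau\|^2_{\tau\psi}\,\frac{d\tau}\tau<\infty .
\]
Let $\Theta$ be a linear combination of derivatives evaluated at a point of $\Omega$, and put $\Theta_\tau(g)=\Theta(ge^{i\tau w})$. The dual norms then satisfy
\begin{equation}\label{PW}
\|\Theta\|^2_{A^2(\Omega)^*}=\frac1\pi\int_0^\infty\tau\,\|\Theta_\tau\|_{\tau\psi}^2\,d\tau .
\end{equation}

\section{Main Results}\label{results}

\subsection{Horizontal spirals and localization}
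In this subsection $R,S>0$ are arbitrary, and $\varphi$ is any smooth function on $\overline{\D}_R\times[-S,S]$ for which, with $a=(a_1,a_2)$,
\begin{equation}\label{hyp}
\lambda\ge0,\qquad|\varphi_t|\le\tfrac1{10},\qquad R|a_t|\le\tfrac1{10},\qquad R|a|\le\tfrac S{20}.
\end{equation}
The domain
\[
G=\{|z|<R,\ |\re w|<S/2,\ \im w>\varphi(z,\re w)\}
\]
is pseudoconvex. Integrals over $\D_R\times(-S,S)$ are taken with respect to $dA\,dt$. We write $|Xg|^2=|X_1g|^2+|X_2g|^2$.

The form $\alpha=dt-a\cdot dx$ satisfies $d\alpha=\lambda\,dx_1\wedge dx_2+(a_t\cdot dx)\wedge\alpha$. Let $r\mapsto c(r,k)$ be a family of plane curves with horizontal lifts $\hat c$. Put $Y=\alpha(\partial_k\hat c)$ and $\mathcal J=\exp\int_0^ra_t\cdot\partial_rc$. Since $\partial_rY=d\alpha(\partial_r\hat c,\partial_k\hat c)$, we have
\begin{equation}\label{var}
\partial_r(Y/\mathcal J)=(\lambda/\mathcal J)\det(\partial_rc,\partial_kc).
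\end{equation}
In particular, $\mathcal J$ is the derivative of the endpoint of a lift with respect to its starting point. It lies in $[1/2,2]$ for curves of length at most $2R$, and it equals $J$ on rays from $0$. Define
\[
b(r,\theta,y)=\int_0^r\frac{\lambda(r'e^{i\theta},T(r'e^{i\theta},y))}{J(r'e^{i\theta},y)}\,r'dr',\qquad
\mu(r,y)=\frac1{2\pi}\int_0^{2\pi}b(r,\theta,y)\,d\theta .
\]
By \eqref{var}, the pull-back of $\alpha$ under $z\mapsto(z,T(z,y))$ is $Jb\,d\theta$. Since $dW\equiv W_t\alpha$ modulo $dz$, it follows that
\begin{equation}\label{dbar}
\Gamma_{\bar z}=\Gamma_y\,\beta,\qquad\text{where }\beta=\frac{ib}{2\bar z}.
\end{equation}
Here $\beta\,d\bar z$ is the $(0,1)$-part of the smooth form $b\,d\theta$, and $d(b\,d\theta)=(\lambda/J)\,dA$.

The first lemma is a capacity estimate. The point is that its constant grows only like $\log\log(R/r_2)$.

\begin{lem}\label{cap}
Let $0<2r_1\le r_2\le R$, $N\ge1$ and $0<N\sigma\le S/4$. Assume that
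\begin{equation}\label{hol}
r_2=R\qquad\text{or}\qquad\int_0^{2\pi}\inf_{|y|\le N\sigma}b(r_2,\theta,y)\,d\theta\ge\sigma .
\end{equation}
Put
\[
Q=1+\log\frac{r_2}{r_1}+\log\Big(1+\log\frac R{r_2}\Big),\qquad \mathcal B=\{|z|<2r_1,\ |t-T(z,0)|<N\sigma/2\}.
\]
Then $\int_{\mathcal B}g^2\le C_N\,Q\,r_1^2\int|Xg|^2$ for all real $g\in C_c^\infty(\D_R\times(-S,S))$, where $C_N$ depends only on $N$.
\end{lem}

\begin{proof}
Write $x(r)=\log^+(r/r_2)$. For $0\le k\le1$ and $|y|\le N\sigma$, lift the spiral
\[
r\mapsto r\exp i(\theta+kx(r)),\qquad 0\le r\le R,
\]
starting at $(0,y)$. The spiral has length at most $2R$. By \eqref{hyp}, all lifts below stay in $|t|<S$.

Fix a point $(z,t)$ and put $x=x(|z|)$. Let $I$ be the set of slopes $k$ for which one of these lifts passes through $(z,t)$. We claim that
\begin{equation}\label{spread}
|I|\lesssim N/(1+x).
\end{equation}
We may assume that $x>0$ and $I\neq\emptyset$. The spiral of slope $k$ through $z$ has initial angle $\theta(k)=\arg z-kx$. Let $y(k)$ be the starting point of its lift through $(z,t)$. For this family of curves, $\det(\partial_rc,\partial_kc)=-r(x-x(r))\le0$. Also $Y=y'(k)$ at $r=0$, and $Y=0$ at $r=|z|$. Hence \eqref{var} and $\lambda\ge0$ give
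\[
y'(k)=\int_0^{|z|}\frac\lambda{\mathcal J}\,(x-x(r))\,r\,dr\ge x\,b(r_2,\theta(k),y(k))\ge0 .
\]
So $I=\{k:|y(k)|\le N\sigma\}$ is an interval. Integrating over $I$ and using \eqref{hol}, we get $2N\sigma\ge\sigma\lfloor x|I|/2\pi\rfloor$. This proves \eqref{spread}.

Since $g$ vanishes at the outer end of each lift, its value at radius $r_0<2r_1$ satisfies
\[
g^2\le2\int_{r_0}^R\frac{dr}{r(1+x(r))}\;\int_0^R(1+x(r))\,|Xg|^2\,r\,dr .
\]
The first integral equals $\log(r_2/r_0)+\log(1+\log(R/r_2))$. For fixed $r$ and $k$, the map $(\theta,y)\mapsto(\arg z,t)$ is injective, with Jacobian in $[1/2,2]$. By \eqref{spread}, integrating the second factor in $(\theta,y,k)$ therefore gives at most $C_N\int|Xg|^2$. Now integrate against $r_0\,dr_0$ over $(0,2r_1)$. The radial parts of the lifts cover $\mathcal B$, so the lemma follows.
\end{proof}

We next turn this estimate into a localization of the Bergman space.

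\begin{lem}\label{weight}
There is an absolute constant $N$ with the following property. Assume the hypotheses of Lemma \ref{cap}, and let $h$ be holomorphic on $\D_{r_1}$ with $|\Gamma(\cdot,0)-h|\le\sigma$. Put
\[
\Pi=\{|z|<r_1/2,\ |w-h(z)|<5\sigma\},
\]
and let $p=(0,w_p)\in G$ with $|w_p-h(0)|\le3\sigma$. Then each $f\in A^2(G\cap\Pi)$ has the same $2$-jet at $p$ as some $F\in A^2(G)$ with $\|F\|\le e^{CQ}\|f\|$.
\end{lem}

\begin{proof}
\emph{Step 1: constants.} For $g_0\in C_c^\infty(\D_1)$ with $0\le g_0\le1$ and $\int g_0\ge1$, put
\[
v_1(z)=|z|^2+C_1\int\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|\,g_0(\zeta)\,dA(\zeta),\qquad
v_2(\omega)=-\log|\omega+10i|+|\omega+10i|^{-2}.
\]
Choose absolute constants $C_1,C_2$ so that $v_1\ge6$ on $\D_{1/2}$ and $v_1\le C_2$ on $\D_1$ for all such $g_0$. Choose $N_1\ge6$ so that $v_2\le-C_2$ for $|\omega|\ge N_1-1$. Set
\[
N_2=2+\sqrt{N_1+4},\qquad N_3=4(N_2+1)^2+N_1+1,\qquad N=4N_3 .
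\]

\emph{Step 2: a subsolution on the boundary.} Take $f_0\in C_c^\infty(\mathcal B)$ with $0\le f_0\le r_1^{-2}$, and with $f_0=r_1^{-2}$ where $|z|\le r_1$ and $|t-T(z,0)|\le N_3\sigma$. For $\eta>0$, let $\mathcal L=X_1^2+X_2^2+\eta\partial_t^2$. For a test function $g$, integrating $X_1(x_1g^2)$ gives $\|g\|\le3R\|X_1g\|$. By \eqref{hyp},
\[
-\int g\,\mathcal Lg\ge\tfrac12\|Xg\|^2+\eta\|g_t\|^2 .
\]
So $\mathcal L\Lambda=f_0$ has a solution $\Lambda\in H^1_0(\D_R\times(-S,S))$. It is smooth in the interior, and $\Lambda\le0$ by the maximum principle. By Lemma \ref{cap},
\[
\tfrac12\|X\Lambda\|^2\le\int f_0|\Lambda|\lesssim(Q\sigma)^{1/2}\|X\Lambda\|,
\]
so $\int f_0|\Lambda|\lesssim Q\sigma$, uniformly in $\eta$. Put $U=\Lambda/(C_3Q)$ with a large absolute constant $C_3$. By Chebyshev's inequality, the open set
\[
E=\{z\in\D_{r_1}: U(z,t)>-1\text{ for some $t$ with }|t-T(z,0)|<\sigma\}
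\]
has at least half the area of $\D_{r_1}$.

\emph{Step 3: a plurisubharmonic function.} For $(z,w)\in G$, define
\[
\Psi_0(z,w)=\max_{|t|\le3S/4}\big(U(z,t)-\re Z^{1/2}\big),\qquad Z=1-i\,\frac{w-W(z,t)}\sigma .
\]
Since $\im(w-W)>-|\re(w-W)|/10$, we have $|\arg Z|\le\pi/2+1/10$ and $|Z|\ge1/2$. Hence $\re Z^{1/2}\ge|Z|^{1/2}/2$. The function $\Psi_0$ is continuous and negative. Where $\Psi_0>-N_2-1$, every maximizing $t$ satisfies
\begin{equation}\label{near}
|t-\re w|\le4(N_2+1)^2\sigma ,
\end{equation}
and so it is an interior maximum.

Restrict to a complex line $w=k(z)$. Then $Z^{1/2}$, as a function of $(z,t)$, is annihilated by $X_1+iX_2$. Every such function $u$ satisfies $(X_1^2+X_2^2)u=i\lambda u_t$. Therefore
\[
(X_1^2+X_2^2)(-\re Z^{1/2})=\frac\lambda{2\sigma}\re\big(W_tZ^{-1/2}\big)\ge0,
\]
because $|\arg(W_tZ^{-1/2})|<\pi/2$. Fix $\eta$, depending on $\varphi,\sigma,R$, so small that $\eta|\partial_t^2Z^{1/2}|\le R^{-2}$ everywhere.

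Suppose that a $C^2$ function $\chi(z)$ touches $\Psi_0(z,k(z))$ from above at a point $z_0$ where $\Psi_0>-N_2-1$. Let $t_0$ be a maximizer there. Then $U-\re Z^{1/2}-\chi$ has a local maximum at $(z_0,t_0)$. Applying $\mathcal L$, we get
\begin{equation}\label{visc}
\Delta\chi(z_0)\ge\frac{f_0(z_0,t_0)}{C_3Q}-\frac1{R^2}.
\end{equation}
By the viscosity characterization of subharmonic functions,
\[
\Psi_1=\max(\Psi_0,-N_2)+|z|^2/R^2
\]
is plurisubharmonic on $G$; vertical lines are covered by continuity. Clearly $|\Psi_1|\lesssim1$.

Put $\omega=(w-h(z))/\sigma$. If $z\in E$ and $|\omega|<N_1$, then $\Psi_0>-1-\sqrt{N_1+4}>-N_2$. By \eqref{near}, $f_0=r_1^{-2}$ at all maximizers. So \eqref{visc} shows that
\begin{equation}\label{strict}
\Psi_1-\frac{|z|^2}{4C_3Qr_1^2}\quad\text{is plurisubharmonic on }G\cap\{z\in E,\ |\omega|<N_1\}.
\end{equation}

\emph{Step 4: moving the positivity to $p$.} Choose $g_0$ supported in $E/r_1$. On $G\cap\{|z|<r_1\}$ we have $\im\omega>-2-|\re\omega|/10$, so $v_2(\omega)$ is smooth, negative and plurisubharmonic there. The function
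\[
V=\max\big(0,\ v_1(z/r_1)+v_2(\omega)-2\big)
\]
vanishes near $|z|=r_1$ and for $|\omega|\ge N_1-1$. Extend it by zero to $G$. On $G\cap\Pi$ the second entry of the maximum is the larger one. Since $\Delta v_1=4-2\pi C_1g_0$, \eqref{strict} shows that
\[
\Psi=2\pi C_1C_3Q\,\Psi_1+V
\]
is plurisubharmonic on $G$. On $G\cap\Pi$ its Hessian dominates an absolute multiple of $|dz|^2/r_1^2+|d\omega|^2$. Also $|\Psi|\lesssim Q$. Apply Lemma \ref{loc} to a multiple of $\Psi$, with $\zeta=(2z/r_1,\ \omega-\omega(p))$.
\end{proof}

\subsection{Translation invariant domains}
For a polynomial or a constant coefficient differential operator, $|\cdot|$ denotes the largest modulus of a coefficient. The next lemma assumes no bound on the derivatives of $\psi$ and no doubling condition.

\begin{lem}\label{rigid}
Let $R\ge1$, let $\psi$ be smooth and subharmonic near $\overline\D_R$, and let $\Omega=\{|z|<R,\ \im w>\psi(z)\}$. Let $m(r)$ be the mean of $\psi$ over $|z|=r$. Put $\mu=\Delta\psi\,dA/2\pi$ and $\mu(r)=\mu(\D_r)=rm'(r)$. Assume that
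\[
-2\le m(1)<0,\qquad \mu(1)\le1,\qquad \mu(1)=1\ \text{ if }R>1 .
\]
Let $k$ be holomorphic on $\D_1$, with $k(0)=0$ and $\im k=\psi-m(1)$ on $|z|=1$. Let $L\ge3+\log R$ and $n\in\{0,2\}$. Then every polynomial $P$ of degree at most $n$ in $(z,w-k(z))$ has the same $n$-jet at $0$ as some $F\in A^2(\Omega)$ with
\[
\|F\|\le L^C|P|\quad(n=0),\qquad\qquad\|F\|\le e^{C(\log L)^3}|P|\quad(n=2).
\]
\end{lem}

\begin{proof}
We may assume that $L$ is large. Put $M=\log L$. Let $K=4$ if $n=0$ and $K=L^{10}$ if $n=2$, and put $l=\log4K$. Let $c_0\le1/2$ be a positive absolute constant, to be fixed below. Take the first integer $\iota\ge0$ for which $r=e^{-\iota l}$ and $Q=M+\iota l$ satisfy
\[
\text{(A)}\quad\mu(r)\le c_0/Q\qquad\text{or}\qquad\text{(B)}\quad\mu(re^{-l})\ge\tfrac{399}{400}\,\mu(r).
\]
Up to and including this index, $\mu(e^{-jl})\le(399/400)^j$. Since (A) fails at the earlier indices, $\iota\lesssim\log M$. Hence $Q\lesssim M$ if $n=0$, and $Q\lesssim M^2$ if $n=2$. Summing the geometric series also gives
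\begin{equation}\label{depth}
m(re^{-l})\ge-Cl .
\end{equation}

Let $\Theta$ be a constant coefficient operator of order at most $n$ in the coordinates $(z,w-k(z))$, evaluated at $0$. By duality, it suffices to prove that
\begin{equation}\label{goal}
\|\Theta\|_{A^2(\Omega)^*}\ge e^{-CQl}|\Theta| .
\end{equation}

We will change coordinates in the following way. Suppose that $1_{\D_{r/8}}\le\chi\le1_{\D_1}$, and that $h$ is holomorphic near $0$ with
\[
\im h=\psi-\int\log|z-\zeta|\,\chi\,d\mu(\zeta)+\mathrm{const}.
\]
By the Riesz formula,
\[
\im(k-h)=\int_{\D_1}\big(\log|1-\bar\zeta z|-(1-\chi)\log|z-\zeta|\big)d\mu(\zeta)+\mathrm{const}.
\]
So the first two derivatives of $k-h$ at $0$ are $O(r^{-2})$. Rewriting $\Theta$ in the coordinates $(z,w-h(z))$ therefore changes $|\Theta|$ by a factor between $e^{-CQ}$ and $e^{CQ}$.

\smallskip
\emph{Case 1: (A) holds.} Take $\chi$ as above, smooth and supported in $\D_{r/4}$. Put
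\[
\psi_0=\int\log|z-\zeta|\,\chi\,d\mu(\zeta),\qquad\psi_1=\psi-\psi_0,\qquad\Omega_1=\{|z|<R,\ \im w>\psi_1\}.
\]
We apply Lemma \ref{weight} to $\varphi=\psi_1$, with $r_1=r/8$, $r_2=1$, $\sigma=1$ and $S$ large. Condition \eqref{hol} holds: either $R=1$, or $\int b(1,\theta,y)\,d\theta\ge\pi$ with $b$ independent of $y$. By \eqref{dbar}, $h=\Gamma(\cdot,0)$ is holomorphic on $\D_{r/8}$, and $\im h=\psi_1$. The number called $Q$ in that lemma is at most a multiple of the present $Q$.

Let $\Theta'$ be the operator $\Theta$ evaluated at $(0,h(0)+i)$. Apply Lemma \ref{weight} to polynomials in $(z,w-h)$, and let $S\to\infty$ using Montel's theorem. We obtain
\[
\|\Theta'\|_{A^2(\Omega_1)^*}\ge e^{-CQ}|\Theta| .
\]
On the other hand, Cauchy's estimates for $ge^{i\tau h}$ on $\D_{r/8}$ give
\[
\|\Theta'_\tau\|_{\tau\psi_1}\le e^{CQ}(1+\tau)^2e^{-\tau}|\Theta| .
\]
By \eqref{PW}, there is an absolute constant $C_4\ge1$, independent of $c_0$, such that
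\begin{equation}\label{low}
\int_0^{C_4Q}\tau\|\Theta'_\tau\|^2_{\tau\psi_1}d\tau\ge e^{-CQ}|\Theta|^2 .
\end{equation}

Fix $c_0=1/(4C_4)$. For $\tau\le C_4Q$ we then have $\tau\mu(r)\le1/4$, and we claim that
\begin{equation}\label{compare}
\|g\|_{\tau\psi}\lesssim r^{-1}\|g\|_{\tau\psi_1}\qquad\text{for holomorphic }g.
\end{equation}
Outside $\D_{r/2}$ we use $\tau\psi_0\ge\frac14\log(r/4)$. On $\D_r$, write $\psi=u+\int_{\D_r}\log|z-\zeta|\,d\mu(\zeta)$ with $u$ harmonic. There $\tau\psi_1\le\tau u+1$. The sub-mean value inequality gives $|g|e^{-\tau u}\lesssim r^{-1}\|g\|_{\tau\psi_1}$ on $\D_{r/2}$. Now \eqref{Jensen} proves \eqref{compare}.

Finally, $\Theta_\tau=e^{\tau(\psi_1(0)+1)}\Theta'_\tau$. Since $\psi_1$ is harmonic and $\psi_0\le0$ on $\D_{r/8}$, we have $\psi_1(0)\ge m(r/8)\ge-Cl$. So \eqref{goal} follows from \eqref{PW}, \eqref{low} and \eqref{compare}.

\smallskip
\emph{Case 2: (B) holds and (A) fails.} Put $r'=r/K$. For $0\le j\le n$, let $\mathcal I_j$ be the set of $\tau$ such that
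\[
\tau\mu(r')=j+1-\eta\quad\text{with}\quad1/L\le\eta\le2/L .
\]
This is an interval of length at least $1/L$ in $[1/2,CQ]$. Rescale $z$ so that the circle of radius $r'$ becomes the unit circle. This changes norms and coefficients by factors of at most $e^{CQ}$. The new outer radius $R'$ satisfies $\log R'\lesssim L$.

Fix $\tau\in\mathcal I_j$ and put $\nu=\tau\mu$. By (B), $\nu\{1/4\le|\zeta|<K\}\le1/100$. Write $\tau\psi=u_0+u_1+u_2$, where
\[
u_0=\int_{|\zeta|<1}\log|z-\zeta|\,d\nu,\qquad u_1=\int_{1\le|\zeta|<K}\log|1-z/\zeta|\,d\nu .
\]
The function $u_2$ is subharmonic. On $\D_K$ it equals $u_2(0)+\tau\im h$, where $h$ is holomorphic, $h(0)=0$, and $h$ is independent of $\tau$ and $j$. By \eqref{depth}, $u_2(0)=\tau m(r')\ge-CQl$.

Apply Lemma \ref{OT} on $\C$ to $\int_{|\zeta|<1}\log|1-\zeta z|\,d\nu(\zeta)$, with the above $\eta$, and call the result $f$. Then $P_j(z)=z^jf(1/z)$ satisfies
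\begin{equation}\label{Pj}
\int_{\D_3}|P_j|^2e^{-2u_0}\,dA\lesssim L .
\end{equation}
Since $u_0$ is bounded above on $\D_3$, the singularity at $0$ is removable. Thus $P_j$ is a monic polynomial of degree $j$, with coefficients $O(L^{1/2})$.

Next apply Lemma \ref{OT} on $\D_{R'}$ to $u_1+u_2$, with exponent $1/L$. Since $(R')^{1/L}\lesssim1$, we get a holomorphic $g$ with $g(0)=1$ and
\begin{equation}\label{g}
\int_{\D_{R'}}|g|^2e^{-2u_1-2u_2}(1+|z|)^{-2+2\eta}\,dA\lesssim Le^{-2u_2(0)} .
\end{equation}
On $\D_K$ we have $u_1\le\frac1{100}\log2K$. Hence
\begin{equation}\label{sup}
|ge^{i\tau h}|\lesssim L^{1/2}K^{1/100}\qquad\text{on }\D_{K/2}.
\end{equation}
These estimates imply
\begin{equation}\label{norm}
\|P_jg\|^2_{\tau\psi}\lesssim L^3e^{-2u_2(0)}\le e^{CQl}.
\end{equation}
Indeed, on $|z|\le1/2$ use \eqref{Pj} and \eqref{sup}. On $1/2\le|z|\le2$ use \eqref{sup}, and apply \eqref{Jensen} to the part of $\nu$ in $1/4\le|\zeta|<4$. On $|z|\ge2$ use \eqref{g} and the bound $|P_j|^2e^{-2u_0}\lesssim L|z|^{-2+2\eta}$.

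If $n=0$, then $|\Theta_\tau(P_0g)|=|\Theta|$, and \eqref{goal} follows from \eqref{PW} and \eqref{norm}.

Let $n=2$, and write $\Theta$ in the coordinates $z'=z/\sqrt K$ and $w-h$. Then
\[
\Theta_\tau(f)=\sum_{q=0}^2c_q(\tau)\,\partial_{z'}^q(fe^{i\tau h})(0),
\]
where the $c_q$ are polynomials of degree at most two. Choose $j$ so that $c_j$ has the largest coefficient, and let $c_*\ge e^{-CQ}|\Theta|$ be the modulus of that coefficient. Since $\mathcal I_j\subset[0,CM^2]$ has length at least $1/L$, Lagrange interpolation gives $|c_j(\tau)|\gtrsim c_*L^{-2}M^{-4}$ on at least half of $\mathcal I_j$. Also $|c_q(\tau)|\lesssim c_*M^4$ on $\mathcal I_j$ for all $q$. By \eqref{sup} and the bound on the coefficients of $P_j$,
\[
K^{-j/2}P_j\,g\,e^{i\tau h}=(z')^j+O\big(L^{1/2}K^{-49/100}\big)=(z')^j+O(L^{-4})\qquad\text{for }|z'|\le1 .
\]
So $|\Theta_\tau(P_jg)|\ge c_*L^{-3}$ on half of $\mathcal I_j$. Again \eqref{PW} and \eqref{norm} give \eqref{goal}.
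\end{proof}

\subsection{Approximation of $D$ by a translation invariant domain}\label{approx}
We return to the setting of Theorem \ref{main}. The derivatives of $\varphi$ are bounded uniformly in $p$, and $|\partial_yb|\lesssim r^2$. We fix $S$, and then $R$, so small that \eqref{hyp} holds and $N|\partial_yb|\le1/2$ for $|y|\le S/4$. Here $N$ is the constant of Lemma \ref{weight}. From now on, implied constants may depend on $D$ and $R$, and $d$ is small. Put $\ell=\log(1/d)$ and $\mu(r)=\mu(r,0)$. Then $\mu(r)=rm'(r)\lesssim r^2$.

The derivative of $r(d-m(r))$ is $d-m-\mu$. It is nonincreasing and cannot vanish on an interval. So $\rho$ is unique, and
\begin{equation}\label{crit}
\mu(r)\le d-m(r)\ \text{ for }r\le\rho,\qquad\mu(\rho)=s\ \text{ if }\rho<R .
\end{equation}
We have $m(c\sqrt d)\le d/2$ for some $c>0$. If $\rho>c\sqrt d$, then $d/2-s\le m(\rho)-m(c\sqrt d)\lesssim s\ell$. Otherwise $s\ge d/2$. In both cases,
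\begin{equation}\label{sbig}
s\gtrsim d/\ell .
\end{equation}

We first select the scale at which to localize.

\begin{lem}\label{scale}
There are $\sigma\in[d\ell^4,d^{9/10}]$ and $0<2r_1\le r_2\le R$ such that \eqref{hol} holds,
\[
\mu(2r_1)\le\sigma/\ell^2,\qquad\rho\le4r_1,\qquad\text{and}\qquad Q\le C_5\log L(p),
\]
where $Q$ is as in Lemma \ref{cap} and $C_5$ is absolute.
\end{lem}

\begin{proof}
For $1\le j\le j_0=\lfloor\ell/(20\log\ell)\rfloor$, let
\[
R_j=\sup\{r\le R:\mu(r)\le d\ell^{2j}\},\qquad L_j=3+\log(R/R_j).
\]
Then $3\le L_j\le\ell$. There is $j<j_0$ with $L_j-L_{j+1}\le100\log L_j$. Otherwise $L_j$ would fall below $\sqrt\ell$ within $1+\ell/(50\log\ell)$ steps, and below $3$ within $\sqrt\ell$ further steps.

Take $r_1=R_j/2$, $r_2=R_{j+1}$ and $\sigma=d\ell^{2j+2}$. If $r_2<R$, then $\mu(r_2)=\sigma$, and \eqref{hol} follows from $N|\partial_yb|\le1/2$. If $2R_j\le R$, then $m(2R_j)\ge\mu(R_j)\log2>d$. So $\rho\le2R_j$ in every case. Since $d^*\le\rho$, we get $L_j\le L(p)+1$, and the bound on $Q$ follows.
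\end{proof}

Write $\mathcal C_rf(z)=\frac1\pi\int_{\D_r}f(\zeta)(z-\zeta)^{-1}dA(\zeta)$. With $\beta=\beta(\cdot,0)$, define on $\D_{2r_1}$
\[
F_0=\mathcal C_{2r_1}\beta-\mathcal C_{2r_1}\beta(0),\qquad\psi=\im F_0 .
\]
Then $\Delta\psi=\im(4\beta_z)=\lambda/J$ and $\psi(0)=0$. So $\psi$ is smooth and subharmonic, and its circular means are the numbers $m(r)$ of Definition \ref{def}.

\begin{lem}\label{model}
We have $|F_0|\le\sigma$. There are holomorphic functions $h,g$ on $\D_{2r_1}$ with $|\Gamma(\cdot,0)-h|\le\sigma$, $1/3\le|g|\le4$, and
\begin{equation}\label{Gam}
\Gamma(\cdot,0)=h+gF_0+O(\sigma^{3/2}).
\end{equation}
The coordinate $\omega=(w-h(z))/g(z)$ satisfies $\omega(p)=id+O(\sigma^{3/2})$. For each fixed $K$ there is $C$ such that, within $\{|z|<2r_1,\ |\omega|<K\sigma\}$,
\begin{equation}\label{sandwich}
\{\im\omega>\psi+C\sigma^{3/2}\}\subset D\subset\{\im\omega>\psi-C\sigma^{3/2}\}.
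\end{equation}
\end{lem}

\begin{proof}
Put $\epsilon=\sigma/\ell^2$. The function $y\mapsto\mu(2r_1,y)$ is nonnegative and has bounded second derivative. Hence $\mu(2r_1,y)\le2\mu(2r_1,0)+Cy^2\lesssim\epsilon$ for $|y|\le\sqrt\epsilon$. For these $y$,
\begin{equation}\label{Cauchy}
\int_{\D_{2r_1}}\frac{|\beta(\zeta,y)|}{|z-\zeta|}\,dA(\zeta)\lesssim\epsilon\ell .
\end{equation}
To see this, integrate first in $\theta$ where $\big||\zeta|-|z|\big|\ge\epsilon$, and use $|\beta|\lesssim1$ on the remaining annulus. In particular, $|F_0|\lesssim\epsilon\ell=\sigma/\ell$.

By \eqref{dbar} and \eqref{Cauchy}, there are holomorphic functions $h_0$ and $h_1$ within $O(\epsilon\ell)$ of $\Gamma(\cdot,0)$ and $\Gamma(\cdot,\sqrt\epsilon)$, respectively. Put $g=(h_1-h_0)/\sqrt\epsilon$. Then
\[
g=\Gamma_y(\cdot,0)+O(\sqrt\sigma),\qquad
\partial_{\bar z}\frac{\Gamma(\cdot,0)-h_0}g=\big(1+O(\sqrt\sigma)\big)\beta .
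\]
Using \eqref{Cauchy} again, we find $(\Gamma(\cdot,0)-h_0)/g=F_0+h_2+O(\sigma^{3/2})$ with $h_2$ holomorphic. So \eqref{Gam} holds with $h=h_0+gh_2$, and $|\Gamma(\cdot,0)-h|\le\sigma$. Since $h(0)=O(\sigma^{3/2})$ and $g(0)=1+O(\sqrt\sigma)$, the formula for $\omega(p)$ follows.

The boundary of the fibre of $D$ over $z$ is the curve $y\mapsto\Gamma(z,y)$. Its part in $|\omega|<K\sigma$ has $|y|\lesssim\sigma$. By Taylor's formula, it is given there by $\omega=F_0(z)+y+O(\sigma^{3/2})$. The fibre lies above this curve, which proves \eqref{sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho'=\min(\rho,r_1/2)$ and $s'=d-m(\rho')$. By Lemma \ref{scale}, $\rho/8\le\rho'\le\rho$. Since $\rho's'\le\rho s$, we also have $s\le s'\le8s$. By \eqref{sbig}, $\sigma^{3/2}\le d^{27/20}=o(s)$.

Let $k$ be holomorphic on $\D_{\rho'}$, with $k(0)=0$ and $\im k=\psi-m(\rho')$ on the boundary circle. Put $c=\omega(p)+k$. Then $\im c\ge\psi+s'-o(s)$ on $\D_{\rho'}$, and $|c|\lesssim\sigma$ on $\D_{\rho'/2}$. By \eqref{sandwich}, $D$ contains the bidisc
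\[
\{|z|<\rho'/2,\ |\omega-c(z)|<s'/2\},
\]
which is centred at $p$. The coordinates $(z,\omega-c)$ have Jacobian comparable to $1$. At $p$, we have $d(\omega-c)=(dw-\gamma'dz)/g(0)$, where $\gamma'=(h+gc)'(0)$. Put $\|\xi\|_p=|\xi_1|/\rho+|\xi_2-\gamma'\xi_1|/s$. Restriction to the bidisc gives
\begin{equation}\label{lower}
I_j^D(p;\xi)\gtrsim(\rho s)^2\|\xi\|_p^{-2j},\qquad j=0,1,2 .
\end{equation}

For the reverse inequality, consider
\[
\Omega=\{|z|<r_1/2,\ \im\omega>\psi-C\sigma^{3/2}\}.
\]
By \eqref{crit}, it satisfies the hypotheses of Lemma \ref{rigid} in the coordinates $(z/\rho',(\omega-\omega(p))/s')$, with $L=L(p)+3$. Let $P$ be a linear form in $(z/\rho',(\omega-c)/s')$ with $(\xi\cdot\partial)P(p)=1$ and $|P|\lesssim\|\xi\|_p^{-1}$. Apply Lemma \ref{rigid} to $P^j/j!$, with $n=0$ if $j=0$ and $n=2$ otherwise. This gives a function in $A^2(\Omega)$ with the jet required in the definition of $I_j$.

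By \eqref{sandwich}, $\Omega\supset G\cap\Pi$. So Lemma \ref{weight} transfers this jet to $A^2(G)$, and by Lemma \ref{scale} the norm grows by at most an absolute power of $L(p)$. The domain $G$ contains the intersection of $D$ with a ball of fixed radius about $p$. So Lemma \ref{loc} transfers the jet to $A^2(D)$, at the cost of a constant. Thus, for an absolute constant $A'$,
\begin{equation}\label{upper}
I_0^D(p)\lesssim L(p)^{A'}(\rho s)^2,\qquad I_j^D(p;\xi)\lesssim e^{A'(\log L(p))^3}(\rho s)^2\|\xi\|_p^{-2j}\quad(j=1,2).
\end{equation}
Since $\rho s=d\,d^*$, the theorem follows from \eqref{BF}, \eqref{lower} and \eqref{upper}, once we show that $\gamma'=\gamma+O(s/\rho)$.

Write $F_0=k_0+\mathcal C_{\rho'}\beta$ on $\overline\D_{\rho'}$. Then $k_0$ is holomorphic and $k_0(0)=im(\rho')$. The mean of $|\mathcal C_{\rho'}\beta|$ over $|z|=\rho'$ is at most a constant times
\[
\frac1{\rho'}\int_0^{\rho'}\mu(r)\log\frac{2\rho'}{\rho'-r}\,dr\lesssim s .
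\]
Therefore $k_1=k_0-c$ has $k_1(0)=O(s)$, and the mean of $|\im k_1|$ over that circle is $O(s)$. It follows that $(gk_1)'(0)=O(s/\rho)$. By \eqref{Gam},
\[
\frac1{2\pi i}\int_{|z|=\rho'}\frac{\Gamma(z,0)}{z^2}\,dz=\gamma'+(gk_1)'(0)+O(s/\rho)=\gamma'+O(s/\rho).
\]
By Stokes' theorem and \eqref{dbar}, replacing $\rho'$ by $\rho$ changes the left side by $O(\mu(\rho)/\rho)$. This is $O(s/\rho)$ by \eqref{crit}.
\end{proof}

\section{An Example}\label{example}
We prove Theorem \ref{ex} by placing two singular models at alternate scales. Let
\[
u_1=\log|1-z|+\re z,\qquad u_2=\log|1-z^2|,\qquad G_j=\{\im w>u_j(z)>-\infty\},\qquad q=(0,i).
\]
Both functions and their gradients vanish at $0$. The mean of $u_j$ over $|z|=r$ is $j\log^+r$.

\begin{lem}\label{models}
\leavevmode
\begin{enumerate}
\item For each $l\ge1$ there is a domain $G'\Subset G_1\cap\{|z|<2e^l\}$ containing $q$ with $\kappa_{G'}(q)\le Cl^{-2}$, where $C$ is absolute.
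\item For each $K$ there is a domain $G'\Subset G_2$ containing $q$ with $I_1^{G'}(q;e_1)\ge K$.
\item For $\widetilde G=\{\im w>u_2-1\}$, the numbers $I_0^{\widetilde G}(q)$ and $I_2^{\widetilde G}(q;e_1)$ are finite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A shear removes the term $\re z$. Over the annulus $e^{-l}<|1-z|<e^l$, the powers $(1-z)^n$, $n\in\mathbb Z$, form an orthogonal basis for each weight. By \eqref{PW}, the kernel at $q$ of the part of $G_1$ over this annulus is
\[
\frac1{2\pi^2}\int_0^\infty\tau e^{-2\tau}\sum_{n\in\mathbb Z}\frac{n+1-\tau}{\sinh\big(2l(n+1-\tau)\big)}\,d\tau\lesssim\int_{\mathbb R}\frac{x\,dx}{\sinh2lx}\lesssim l^{-2}.
\]
Bergman kernels converge along increasing exhaustions, so (1) follows.

(2) Let $\{\tau\}$ be the fractional part of $\tau$. If $\|g\|_{\tau u_2}<\infty$, then $g=(1-z^2)^{\lfloor\tau\rfloor}g_1$, where $g_1$ is entire and $\int|g_1|^2|1-z^2|^{-2\{\tau\}}dA<\infty$. Hence $g_1$ is constant, and it can be nonzero exactly when $\{\tau\}>1/2$. So every function in $A^2(G_2)$ is even in $z$. If (2) failed, Montel's theorem would give $F\in A^2(G_2)$ with $F_z(q)=1$, which is impossible.

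(3) Consider $F=\int f(\tau)(1-z^2)^{\lfloor\tau\rfloor}e^{i\tau w}d\tau$, with $f$ bounded and supported in $[0.6,0.9]\cup[1.6,1.9]$. These functions lie in $A^2(\widetilde G)$ and have $F_z(q)=0$. The functions $1,\tau,\lfloor\tau\rfloor$ are linearly independent on that set. So $F(q)$, $F_w(q)$ and $F_{zz}(q)$ can be prescribed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ex}]
Let $j(k)=1$ for odd $k$ and $j(k)=2$ for even $k$. We construct
\[
\varphi(z)=\sum_{k\ge1}d_k\,v_k(z/r_k).
\]
Here $v_k\ge u_{j(k)}$ is smooth and subharmonic, and equals $u_{j(k)}$ outside small discs around the poles. It is obtained by composing the logarithm with a smooth convex increasing function. The numbers $d_k>0$ will be so small that the series converges in $C^\infty(\D_4)$, with $|\varphi|\le1/4$.

Fix a smooth convex function $\chi$ that vanishes exactly on $(-\infty,1]$ and has $\chi(4)\ge10$. Let $D$ be the component of
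\[
\{|z|<4,\ \varphi(z)-\im w+c\,\chi(|z|^2+|w|^2)<0\}
\]
that has $0$ on its boundary. By Sard's theorem, we can choose $c\ge1$ so that $D$ is smooth. It is pseudoconvex, it lies in the ball of radius $2$, and it coincides with $\{\im w>\varphi(z)\}$ in the ball of radius $1/2$.

Put $r_0=1/2$, and suppose that the first $k-1$ terms have been chosen. On $\D_{r_{k-1}/2}$ their sum is $\im h_k$, where $h_k$ is holomorphic and $h_k(0)=h_k'(0)=0$. Let $U_k$ be the ball of radius $r_{k-1}/2$ about $0$. By Lemma \ref{loc}, $I_j^D\le C_kI_j^{D\cap U_k}$ at points within $r_{k-1}/4$ of $0$, where $C_k$ depends only on $r_{k-1}$. We will use
\[
p_k=(0,id_k),\qquad\Phi_k(z,w)=\Big(\frac z{r_k},\frac{w-h_k(z)}{d_k}\Big),\qquad\Phi_k(p_k)=q .
\]

For even $k$, take $G'_k$ from Lemma \ref{models}(2) with $K=kC_k$, and then take $r_k$ small. For odd $k$, take $r_k$ small, and then take $G'_k$ from Lemma \ref{models}(1) with $l=\frac12\log(1/r_k)$. In both cases we can arrange that $r_k<r_{k-1}/10$ and that $\Phi_k^{-1}(G'_k)\subset U_k$ for all small $d_k$.

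Next choose $v_k$ equal to $u_{j(k)}$ on the projection of $G'_k$ and on $\D_{3/4}$, with circular means within $1/10$ of those of $u_{j(k)}$. Then choose $d_k<r_k$ small. We require all later terms to be so small that their sum has modulus at most $d_k/10$ and $\Phi_k^{-1}(G'_k)\subset D$. For even $k$ we then also have $\Phi_k(D\cap U_k)\subset\widetilde G$.

For large $k$, the nearest boundary point to $p_k$ is $0$, and
\[
\big|m(r)/d_k-j(k)\log^+(r/r_k)\big|\le1/5\qquad\text{for }r\le r_{k-1}/2 .
\]
Hence $d^*(p_k)\approx\rho(p_k)\approx r_k$. For odd $k$,
\[
\kappa_D(p_k)\le(r_kd_k)^{-2}\kappa_{G'_k}(q)\lesssim\big(r_kd_k\log(1/r_k)\big)^{-2},
\]
which proves (1). For even $k$, at $(p_k;e_1)$ we have
\[
I_0^D\lesssim C_kr_k^2d_k^2,\qquad I_1^D\ge kC_kr_k^4d_k^2,\qquad I_2^D\lesssim C_kr_k^6d_k^2 .
\]
By \eqref{BF}, $r_k^2B_D(p_k;e_1)^2\lesssim1/k$ and $2-H_D(p_k;e_1)\gtrsim k^2$. This proves (2).
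\end{proof}

\end{document}
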